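\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\partial D}
\newcommand{\sa}{\mathsf a}
\newcommand{\cost}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Perturbation of nondivergence harmonic measure]
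{Carleson Perturbations of Nondivergence Harmonic Measure with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL_k=A_k:\nabla^2$, $k=0,1$, be uniformly elliptic operators in a bounded Lipschitz domain $D\subset\R^n$ whose coefficients differ by a Carleson perturbation. We ask whether solvability of the Dirichlet problem in some $L^p$ passes from $\cL_0$ to $\cL_1$. In the plane it does, for all measurable coefficients. For $n\ge3$ it does not: the harmonic measure of $\cL_0$ can be comparable to that of the Laplacian, and that of $\cL_1$ singular, while $A_1-A_0$ is as small as we please and decays at any prescribed rate. In every dimension the answer is positive when just one of the two matrices has small mean oscillation. In that case the supremum in the Carleson condition can be replaced by an $L^q$ average with any $q>1$, and this range of $q$ is sharp.
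\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with surface measure $\sigma$. For $0<\lambda\le1$ let $\cE(\lambda)$ be the set of symmetric matrices with $\lambda|\xi|^2\le A\xi\cdot\xi\le\lambda^{-1}|\xi|^2$. This paper concerns the Dirichlet problem
\begin{equation}\label{dir}
\cL u=A:\nabla^2u=\sum_{i,j}a^{ij}\partial_{ij}u=0\ \text{ in }D,\qquad u=g\ \text{ on }\dd,
\end{equation}
with $A:D\to\cE(\lambda)$ measurable and $g\in C(\dd)$. For smooth $A$ the solution is $u(x)=\int g\,d\omega^x$, where $\omega^x$ is the harmonic measure. In general we take smooth matrices $A^k:\R^n\to\cE(\lambda)$ which tend to $A$ a.e.\ in $D$ and whose solutions converge uniformly for every $g$. The limit is again of the form $\int g\,d\omega^x$, and we call $\omega$ a harmonic measure of $\cL$. Such limits always exist. They are unique whenever \eqref{dir} has strong solutions, but not in general \cite{N,Sa}. Our results hold for every choice of the limit.

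Put $\delta(x)=\dist(x,\dd)$ and $Nu(z)=\sup\{|u(x)|:|x-z|\le C_D\delta(x)\}$ for $z\in\dd$, where $C_D\ge2$ is a fixed large constant. The operator $\cL$ satisfies $\cD_p$, $1<p<\infty$, if
\[
\|Nu\|_{L^p(d\sigma)}\le C_p\|g\|_{L^p(d\sigma)}\qquad\text{for all }g\in C(\dd).
\]
Let $\cL_k=A_k:\nabla^2$, $k=0,1$, be two operators as above, with harmonic measures $\omega_k$. We measure their disagreement on $B(x)=B_{\delta(x)/2}(x)$ by
\[
\sa_q(x)=\Big(\fint_{B(x)}|A_1-A_0|^q\Big)^{1/q},\qquad 1\le q\le\infty,
\]
with the essential supremum when $q=\infty$. Writing $\triangle_r(z)=B_r(z)\cap\dd$ and $T_r(z)=B_r(z)\cap D$, we consider the Carleson condition
\begin{equation}\label{carl}
\int_{T_r(z)}\frac{\sa_q(x)^2}{\delta(x)}\,dx\le M\,\sigma(\triangle_r(z)),\qquad z\in\dd,\ r>0.
\end{equation}
It becomes weaker as $q$ decreases. For $q=2$ it says just that $|A_1-A_0|^2\delta^{-1}dx$ is a Carleson measure. Finally, we say that $A$ has \emph{oscillation at most $\varrho$} if, for some $\theta\in(0,\frac12]$,
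\begin{equation}\label{bmo}
\fint_{B_r(x)}|A-A_{B_r(x)}|\le\varrho\qquad\text{for }x\in D,\ r\le\theta\delta(x).
\end{equation}

\begin{thm}\label{main}
Let $1<q\le\infty$ and assume \eqref{carl}. There are $\varrho_0=\varrho_0(n,\lambda,q)>0$ and $q_0=q_0(\lambda)<\infty$ with the following property. Suppose that either
\begin{enumerate}
\item[(a)] one of the matrices $A_0$, $A_1$ has oscillation at most $\varrho_0$, or
\item[(b)] $n=2$ and $q\ge q_0$.
\end{enumerate}
If $\cL_0$ satisfies $\cD_p$, then $\cL_1$ satisfies $\cD_{p_1}$ for some $p_1<\infty$. If $M$ is small enough, depending on $n,\lambda,q,\theta,D,p$ and $C_p$, then one can take $p_1=p$.
\end{thm}

In higher dimensions (a) cannot be dropped. Indeed, closeness of the coefficients then gives no information at all about the harmonic measures. Below, $\omega_P$ is the harmonic measure of $P:\nabla^2$.

\begin{thm}\label{counter}
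Let $n\ge3$. For every $\lambda$ there is $\lambda_1=\lambda_1(n,\lambda)>0$ with the following property. Let $P_0,P_1:D\to\cE(\lambda)$ be smooth, let $\varphi:D\to(0,\infty)$ be continuous, and let $0<\eta<1$. Then there are smooth $A_0,A_1:D\to\cE(\lambda_1)$ with $|A_1-A_0|\le\varphi$ and
\begin{equation}\label{comp}
(1-\eta)\,\omega_{P_k}^x\le\omega_k^x\le(1+\eta)\,\omega_{P_k}^x,\qquad x\in D,\ k=0,1.
\end{equation}
In particular, \eqref{carl} can hold with $q=\infty$ and arbitrarily small $M$, while $\cL_0$ satisfies $\cD_p$ for all $p\ge2$ and $\omega_1\perp\sigma$.
\end{thm}

The last result shows that $q=1$ is not allowed in Theorem~\ref{main}, and that $\varrho_0$ must tend to $0$ as $q\to1$.

\begin{thm}\label{sharp}
Let $n\ge2$ and $0<\varrho\le\frac12$. There are $q>1$ and matrices $A_0,A_1$, smooth in $D$, such that $|A_k-I|\le\varrho$, \eqref{carl} holds, $\cL_0$ satisfies $\cD_p$ for all $p\ge2$, and $\omega_1\perp\sigma$.
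\end{thm}

For divergence form operators with bounded measurable coefficients and $q=\infty$, the perturbation theorem is due to Fefferman, Kenig and Pipher \cite{FKP}, after Dahlberg \cite{D3}. Kenig \cite[Problem 3.3.9]{K} raised the corresponding question in nondivergence form. Rios \cite{R1} gave a partial answer, for $q=\infty$ and with both matrices of small BMO modulus, and later allowed drift terms \cite{R2}. Dindo\v s and Wall \cite{DW} proved that the exponent $p$ is preserved when $q=\infty$, $A_0$ has small BMO modulus and $M$ is small; these hypotheses force $A_1$ to have small modulus too. Theorem~\ref{main} contains these perturbation theorems for operators without drift. Together with Theorem~\ref{counter}, it shows that the theorem of \cite{FKP} holds for general nondivergence operators if and only if $n=2$.

The proof of Theorem~\ref{main} uses neither area functions nor sawtooth regions. We apply the rough operator to a power of a solution of the regular one, corrected by a Green potential. This is an analytic version of the exponential martingale argument behind Girsanov's theorem. The weighted estimates of Fabes and Stroock \cite{FS} are essential. To reach $q>1$ we localize Escauriaza's result \cite{Es} on the small oscillation of adjoint solutions, by a stopping time argument in the spirit of Caffarelli and Peral \cite{CP}.

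The examples are built by iterated lamination, with perturbed test functions as in \cite{Ev}. Multiscale constructions also underlie the nonuniqueness examples \cite{N,Sa}, and Section~\ref{s:sharp} uses a staircase laminate in the sense of Faraco \cite{Fa}. Le, Sun and Tran \cite{LST} recently used rank-one splittings in $\R^3$ to amplify the Hessian of one solution and so disprove the $W^{1,1}$ estimate. What we amplify here is the distance between two operators.

\begin{rem}
Singular harmonic measures for continuous coefficients go back to Modica, Mortola and Salsa \cite{MMS}, who worked in a smooth planar domain. We need such an example in every Lipschitz domain, with a known rate at the boundary, and give one in Proposition~\ref{sing}. We do not determine the best ellipticity constant $\lambda_1$ in Theorem~\ref{counter}.
\end{rem}

\section{Preliminaries}

The constants in $\lesssim$ and $\approx$, as well as $c$ and $C$, depend only on $n,\lambda,q,\theta$ and $D$ unless we say otherwise. We write $f_Y=\fint_Yf$, $W(Y)=\int_YW$, $\chi_Y$ for a characteristic function, $|A|$ for the operator norm, and $tB$ for a concentric dilate. A point of $\dd$ nearest to $x$ is denoted by $\hat x$. Standard facts on weights and maximal functions are taken from \cite{St}.

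\subsection{A priori estimates}
Call $\cL$ \emph{strongly solvable} if for all $g\in C(\dd)$ and $F\in L^\infty(D)$ there is $u\in C(\overline D)\cap W^{2,n}_\loc(D)$ with $\cL u=-F$ and $u=g$ on $\dd$. Then
\[
u(x)=\int g\,d\omega^x+GF(x),\qquad GF(x)=\int_DG(x,y)F(y)\,dy,
\]
where $G\ge0$ is the Green's function. From \cite[Ch.~9]{GT} we use the Aleksandrov--Bakelman--Pucci (ABP) maximum principle, the Harnack and weak Harnack inequalities, and the boundary estimate
\begin{equation}\label{bdry}
|u(x)|\lesssim(|x-z|/r)^\alpha\sup_{T_r(z)}|u|\qquad\text{if $\cL u=0$ in $T_r(z)$ and $u=0$ on $\triangle_r(z)$.}
\end{equation}
Solutions with given data thus have a modulus of continuity on $\overline D$ that does not depend on the operator. After decreasing $\alpha>0$, this modulus is $C_gt^\alpha$ for Lipschitz $g$. Take a ball $B_{cr}(y)\subset B_r(z)\setminus D$ and $\beta$ large. Comparison with the supersolution $1-(cr/|x-y|)^\beta$ gives
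\begin{equation}\label{rsq}
G\chi_{T_r(z)}\lesssim r^2\quad\text{in }D.
\end{equation}

We also use the interior estimate
\begin{equation}\label{cz}
\|\nabla^2v\|_{L^\nu(B_r)}\lesssim r^{-2}\|v\|_{L^\nu(B_{2r})}+\|\cL v\|_{L^\nu(B_{2r})},\qquad v\in W^{2,\nu}(B_{2r}).
\end{equation}
For given $\nu\in(n,\infty)$ it holds if the mean oscillation of $A$ on all balls in $B_{2r}$ is below a constant depending on $n,\lambda,\nu$ (\cite{CFL}; see \cite[\S2.1]{R1} for this formulation). If $n=2$ it holds for every $A$, with some $\nu=\nu(\lambda)>2$ \cite{Ca}. Mollifying the coefficients, one sees that $\cL$ is strongly solvable, with solutions in $W^{2,\nu}_\loc$, if it has small enough oscillation or if $n=2$. Operators with coefficients smooth in $D$ are strongly solvable as well. By the ABP principle, a strongly solvable operator has only one harmonic measure.

\begin{lem}\label{pot}
Let $\cL$ be strongly solvable. There is a constant $R_0$ such that
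\[
\sup_DGF\le2\sup_{x\in\supp F}G\big(F\chi_{B_{R_0\delta(x)}(x)}\big)(x)
\]
for all bounded $F\ge0$ with compact support in $D$. In particular,
\begin{equation}\label{layer}
G\chi_{\{t\le\delta\le2t\}}\lesssim t^2,\qquad t>0.
\end{equation}
\end{lem}

\begin{proof}
The maximum of $GF$ is attained at some $x\in\supp F$. The potential of the part of $F$ outside $B_{R_0\delta(x)}(x)$ is a solution in $T_{(R_0-1)\delta(x)}(\hat x)$, vanishes on $\dd$, and is at most $GF(x)$. By \eqref{bdry}, its value at $x$ is at most $\frac12GF(x)$ if $R_0$ is large. Now \eqref{layer} follows from \eqref{rsq}.
\end{proof}

\subsection{Harmonic measure and adjoint solutions}
Let $\omega$ denote harmonic measure with a fixed pole, and let $x_\triangle$ be a corkscrew point for the boundary ball $\triangle$. By \cite{Ba,FGMS}, $\omega$ is doubling, $Nu$ is comparable to the maximal function of $g\ge0$ with respect to $\omega$, and
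\begin{equation}\label{pole}
\omega^{x_\triangle}(Y)\approx\omega(Y)/\omega(\triangle),\qquad Y\subset\triangle.
\end{equation}
The constants depend only on $n,\lambda,D$, so these facts persist for limits of smooth operators. Hence, as in \cite[\S2]{R1}, $\cD_p$ is equivalent to the reverse H\"older condition with exponent $p'$ for $d\omega/d\sigma$. So $\cD_p$ holds for some $p$ if and only if $\omega\in A_\infty(d\sigma)$, and $\cD_p$ implies $\cD_{p/t}$ for some $t\in(1,2]$. The Laplacian satisfies $\cD_p$ for $p\ge2$, and its harmonic measure is mutually absolutely continuous with $\sigma$ \cite{D1,D2}.

Now let $A$ be smooth in $D$. Exhausting $D$ by smooth subdomains gives
\begin{equation}\label{green}
\Phi(x)=\int\Phi\,d\omega^x-G(\cL\Phi)(x),\qquad \Phi\in C(\overline D)\cap W^{2,n}_\loc(D),
\end{equation}
provided the positive or the negative part of $\cL\Phi$ has finite potential at $x$. The function $W=G(x_0,\cdot)$ is smooth and satisfies $\partial_{ij}(a^{ij}W)=0$ away from $x_0$. By \cite[\S2]{FS}, for every ball with $10B\subset D$, whether or not it contains $x_0$,
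\begin{equation}\label{fs}
W(2B)\lesssim W(B),\qquad
\Big(\fint_BW^{\frac n{n-1}}\Big)^{\frac{n-1}n}\lesssim W_B\lesssim\Big(\fint_BW^{-\beta}\Big)^{-1/\beta}.
\end{equation}
Here $\beta>0$ and the constants depend only on $n,\lambda$. The last inequality is the $A_\infty$ property, which follows from the other two.

\section{The main local estimate}

Since $\sa_q$ increases with $q$, it suffices to prove Theorem~\ref{main} for $q<\infty$. In case (a) put $\nu=\max(2q',2n)$, and let $\cL_*=A_*:\nabla^2$ be an operator with oscillation at most $\varrho_0$. The number $\varrho_0$ is taken small enough for \eqref{cz} and for Lemma~\ref{weight} below. In case (b) put $\nu=\nu(\lambda)$, $q_0=2\nu/(\nu-2)$ and $\theta=\frac12$, and let $\cL_*$ be arbitrary. Objects attached to $\cL_*$ carry a star.

Cover $D$ by balls $B_j=B_{r_j}(x_j)$ with $r_j=\theta\delta(x_j)/100$, such that the balls $4B_j$ have bounded overlap. Let $\cL=A:\nabla^2$ have smooth coefficients $A:\R^n\to\cE(\lambda)$. For $\rho>0$ set
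\begin{equation}\label{Fdef}
E=A-A_*,\qquad b_j=\Big(\fint_{2B_j}|E|^q\Big)^{1/q},\qquad
F_\rho=\sum_{r_j\ge\rho}b_j^2r_j^{-2}\chi_{B_j}.
\end{equation}

\begin{thm}\label{local}
Let $m>0$.
\begin{enumerate}
\item[(i)] If $G_*F_\rho\le m$ in $D$, then $GF_\rho\le Cme^{Cm}$ in $D$.
\item[(ii)] There is $c_0>0$ with the following property. Suppose that $GF_\rho\le m$ in $D$, that $0<s\le2$, and that $sm\le c_0(s-1)^2$. Let $g>0$ be Lipschitz and $h(x)=\int g\,d\omega_*^x$. Then, for all $x\in D$,
\begin{align*}
\int g^s\,d\omega^x&\le Ch(x)^s+C_g\rho^\alpha&&\text{if }s<1,\\
h(x)^s&\le C\int g^s\,d\omega^x+C_g\rho^\alpha&&\text{if }s>1.
\end{align*}
\end{enumerate}
The constants do not depend on $\rho$ or on the smoothness of $A$.
\end{thm}

Fix $x_0\in D$ and let $W=G(x_0,\cdot)$. The proof rests on two lemmas.

\begin{lem}\label{weight}
There is $\gamma\in(0,1]$ such that, for every $j$ and every $f\ge0$,
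\[
\int_{B_j}W|E|f\lesssim W(B_j)\,b_j^\gamma\Big(\fint_{2B_j}f^\nu\Big)^{1/\nu}.
\]
If $x_0\notin4B_j$, the same holds with $b_j$ in place of $b_j^\gamma$.
\end{lem}

\begin{lem}\label{hess}
Let $v\in W^{2,\nu}_\loc(D)$ satisfy $\cL_*v=0$ or $\cL_*v=-F_\rho$. Put
\[
\mu_j=\inf_{B_j}v,\qquad
o_j(v)^2=\frac{r_j^2}{W(B_j)}\int_{4B_j\cap\{v<\mu_j\}}|\nabla v|^2\,W.
\]
Then
\[
\osc_{B_j}v+r_j^2\Big(\fint_{2B_j}|\nabla^2v|^\nu\Big)^{1/\nu}\lesssim\min\{\osc_{4B_j}v,\ o_j(v)\}.
\]
\end{lem}

The restriction to $\{v<\mu_j\}$ in Lemma~\ref{hess} will let us use steep exponential weights. We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{local}]
Put $w_j=W(B_j)r_j^{-2}$. By \eqref{layer},
\begin{equation}\label{tail}
w_j\lesssim1,\qquad\sum_{r_j<\rho}w_jr_j^\alpha\lesssim\rho^\alpha.
\end{equation}
Let $J=\{j:r_j\ge\rho,\ x_0\notin4B_j\}$. Only boundedly many $j$ have $x_0\in4B_j$, and $b_j\lesssim1$ for all $j$.

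(i) Let $V=G_*F_\rho$ and $\Psi=(1-e^{-KV})/K$, with $K\ge1$ to be chosen. Then $0\le\Psi\le m$ and
\[
-\cL\Psi=e^{-KV}\big(F_\rho+KA\nabla V\cdot\nabla V-E:\nabla^2V\big).
\]
Since $F_\rho=0$ where $\delta<\rho$, \eqref{bdry} gives $V\lesssim m\min\{1,(\delta/\rho)^\alpha\}$. By the two lemmas and \eqref{tail}, the balls with $j\notin J$ contribute at most $Cm$ to $\int W|E||\nabla^2V|$. Write $o_j=o_j(V)$ and $\mu_j=\inf_{B_j}V$. Then \eqref{green} and the two lemmas give
\begin{equation}\label{Xup}
X:=\int We^{-KV}\big(F_\rho+KA\nabla V\cdot\nabla V\big)\le Cm+C\sum_{j\in J}w_je^{-K\mu_j}b_jo_j<\infty.
\end{equation}
On $B_j$ we have $V\le\mu_j+Co_j$, and $o_j$ involves only points where $V<\mu_j$. Hence
\[
X\ge c\sum_{j\in J}w_je^{-K\mu_j}\big(b_j^2e^{-CKo_j}+Ko_j^2\big).
\]
We claim that, for $K$ large,
\[
Cb_jo_j\le\tfrac c2\big(b_j^2e^{-CKo_j}+Ko_j^2\big).
\]
As $b_j\lesssim1$, the second term on the right suffices when $Ko_j$ exceeds a constant $C_1$ independent of $K$. Otherwise $e^{-CKo_j}\ge e^{-CC_1}$, and the claim follows from the inequality of arithmetic and geometric means. So the sum in \eqref{Xup} can be absorbed, and $X\lesssim m$. Therefore $GF_\rho(x_0)\le e^{Km}X\lesssim me^{Km}$.

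(ii) Now let $V=GF_\rho$ and
\[
\Phi=h^s(1+V/m)^{(1-s)/2}.
\]
Then $\Phi\approx h^s$ in $D$ and $\Phi=g^s$ on $\dd$. With $\xi=\nabla h/h$ and $\zeta=\nabla V/(m+V)$, a direct computation gives
\[
\frac{\cL\Phi}{(s-1)\Phi}=\frac s{s-1}\,\frac{E:\nabla^2h}h+\frac{F_\rho}{2(m+V)}
+sA\xi\cdot\xi-sA\xi\cdot\zeta+\frac{s+1}4A\zeta\cdot\zeta.
\]
Completing the square in $\zeta$, we get
\begin{equation}\label{LPhi}
\frac{\cL\Phi}{s-1}\ge\Phi\Big(\frac{s\lambda}{s+1}\,\frac{|\nabla h|^2}{h^2}+\frac{F_\rho}{4m}
-\frac{Cs}{|s-1|}\,\frac{|E||\nabla^2h|}h\Big).
\end{equation}
Integrate this against $W$. By Harnack's inequality, $h\approx h(x_j)$ and $\Phi\approx\Phi(x_j)$ on $4B_j$. With $o_j=o_j(h)/h(x_j)$, the two positive terms contribute at least
\[
c\sum_{j\in J}\Phi(x_j)w_j\big(so_j^2+b_j^2/m\big)\ge2c\sqrt{s/m}\,\sum_{j\in J}\Phi(x_j)w_jb_jo_j.
\]
By the two lemmas, the integral of the last term of \eqref{LPhi} over the balls with $j\in J$ is at most $Cs|s-1|^{-1}$ times the same sum. It is therefore absorbed if $sm\le c_0(s-1)^2$.

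Consider the remaining balls. If $r_j\ge\rho$, comparison with a paraboloid gives $b_j^2\lesssim V(x_j)\le m$. So the balls with $r_j\ge\rho$ and $x_0\in4B_j$ contribute at most $C\min\{1,m^{\gamma/2}\}\Phi(x_0)$ to $\int W\Phi|E||\nabla^2h|/h$. Those with $r_j<\rho$ contribute at most $C_g\rho^\alpha$, by \eqref{tail} and the bound $\osc_{4B_j}h\le C_gr_j^\alpha$. Thus \eqref{green} applies, and it yields
\[
\operatorname{sign}(s-1)\Big(\int g^s\,d\omega^{x_0}-\Phi(x_0)\Big)\ge-C\min\{1,m^{\gamma/2}\}\,\Phi(x_0)-C_g\rho^\alpha.
\]
This is the assertion for $s<1$. For $s>1$ we have $m\le c_0$, and we take $c_0$ so small that $Cc_0^{\gamma/2}\le\frac12$.
\end{proof}

\subsection{Proof of Lemma~\ref{weight}}
Write $B=B_j$ and let $1/\bar q=1/n-1/\nu$. By H\"older's inequality and \eqref{fs},
\[
\int_BW|E|f\lesssim W(B)\Big(\fint_B|E|^{\bar q}\Big)^{1/\bar q}\Big(\fint_Bf^\nu\Big)^{1/\nu}.
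\]
Since $E$ is bounded, this proves the first assertion with $\gamma=\min\{1,q/\bar q\}$. In case (b) we have $\bar q=q_0\le q$, so nothing more is needed. From now on assume (a) and $x_0\notin4B$.

For a cube $Q$ of center $x_Q$ and side $\ell$, let $B^Q=B_{R\ell}(x_Q)$. We claim that for every $\kappa>0$ there are $R$ and $\eta$, depending only on $n,\lambda,\kappa$, such that if $\varrho_0\le\eta$ and $B^Q\subset2B$, then
\begin{equation}\label{gr}
\fint_{B^Q}|E|\le\eta\quad\Longrightarrow\quad\fint_Q|W-W_Q|\le\kappa W_Q.
\end{equation}
To see this, normalize $W_{B^Q}=1$ and let $\bar A$ be the average of $A_*$ on $B^Q$. Then $\fint_{B^Q}|A-\bar A|\le2\eta$. Fix $t\in(1,\frac n{n-1})$. Let $W'$ be the solution in $L^t(\R^n)$ of
\[
\bar A:\nabla^2W'=\partial_{ik}\big((\bar a^{ik}-a^{ik})W\chi_{B^Q}\big).
\]
The Calder\'on--Zygmund theorem, H\"older's inequality and \eqref{fs} give $(\fint_{B^Q}|W'|^t)^{1/t}\lesssim\eta^{\beta'}$ for some $\beta'>0$. The function $H=W-W'$ solves $\bar A:\nabla^2H=0$ in $B^Q$, and $\fint_{B^Q}|H|\lesssim1$. Hence $\osc_QH\lesssim1/R$, and
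\[
\fint_Q|W-H(x_Q)|\lesssim R^{-1}+R^n\eta^{\beta'}.
\]
The mean value property on an ellipsoid of size comparable to $B^Q$, together with the doubling of $W$, gives $H(x_Q)\ge c-C\eta^{\beta'}$. Choosing $R$ large and then $\eta$ small proves \eqref{gr}.

Cover $B$ by boundedly many cubes $Q_0$ of side comparable to $r_j/R$, such that $B^Q\subset2B$ for every dyadic subcube $Q$ of $Q_0$. Fix $Q_0$. Let $Q_i$, $i\ge1$, be the maximal dyadic subcubes with $\fint_{B^{Q_i}}|E|>\eta$; one of them may be $Q_0$ itself. Define $\widetilde W=W_{Q_i}$ on $Q_i$, and $\widetilde W=W$ on the rest of $Q_0$. Then
\[
\fint_Q|\widetilde W-\widetilde W_Q|\le\kappa\widetilde W_Q\qquad\text{for every dyadic }Q\subset Q_0.
\]
Indeed, $\widetilde W$ is constant on $Q$ if $Q$ lies in some $Q_i$, and otherwise we use \eqref{gr} and Jensen's inequality. The dyadic Fefferman--Stein inequality and the maximal theorem now give
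\[
\|\widetilde W-W_{Q_0}\|_{L^\nu(Q_0)}\le C(n,\nu)\,\kappa\,\|\widetilde W\|_{L^\nu(Q_0)}<\infty.
\]
We fix $\kappa=1/(2C(n,\nu))$, which determines $R$, $\eta$ and $\varrho_0$. We obtain
\[
\Big(\fint_{Q_0}\widetilde W^\nu\Big)^{1/\nu}\lesssim W_{Q_0}\lesssim W_B.
\]

Let $\cM$ be the uncentered maximal operator. Put $E^*=\cM(|E|\chi_{2B})$ and $f^*=\cM(f^n\chi_{2B})^{1/n}$. On $Q_i$ we have $E^*\ge\eta$, so \eqref{fs} gives
\[
\int_{Q_i}W|E|f\lesssim W(Q_i)\Big(\fint_{Q_i}f^n\Big)^{1/n}\lesssim\int_{Q_i}\widetilde WE^*f^*.
\]
Off these cubes, $W|E|f\le\widetilde WE^*f^*$ a.e. Since $1/q+2/\nu\le1$, $q>1$ and $\nu>n$, H\"older's inequality and the maximal theorem finish the proof.\qed

\subsection{Proof of Lemma~\ref{hess}}
Rescale so that $B_j$ is the unit ball, and write $B_t$ for $tB_j$ in this proof. Let $F=-\cL_*v$ and $f=(\mu_j-v)^+$. Fix $1\le t_1<t_2\le4$ and put $w=v-\inf_{B_{t_2}}v$.

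Let $y\in B_{t_2}$ and $\tau=(t_2-|y|)/10$. By the form of $F_\rho$, the ball $B_{2\tau}(y)$ contains a ball of radius comparable to $\tau$ on which $F\gtrsim\|F\|_{L^\infty(B_\tau(y))}$. Comparison with a paraboloid on that ball, followed by the weak Harnack inequality, shows that $\tau^2\|F\|_{L^\infty(B_\tau(y))}\lesssim w(y)$. Harnack's inequality with right-hand side then gives
\[
\sup_{B_{\tau/2}(y)}w+\tau^2\|F\|_{L^\infty(B_\tau(y))}\lesssim w(y).
\]
Two points of $\overline B_{t_1}$ can be joined by a chain of $O(\log(10/(t_2-t_1)))$ such balls, and $\inf_{B_1}w=\sup_{B_{t_2}}f$. Hence, for some constant $\Lambda$,
\[
\sup_{B_{t_1}}w+\|F\|_{L^\infty(B_{t_1})}\lesssim(t_2-t_1)^{-\Lambda}\sup_{B_{t_2}}f.
\]
Apply this with an intermediate radius, and use \eqref{cz} and the Sobolev embedding. With a larger $\Lambda$,
\begin{equation}\label{drop}
\|\nabla v\|_{L^\infty(B_{t_1})}+\|\nabla^2v\|_{L^\nu(B_{t_1})}\lesssim(t_2-t_1)^{-\Lambda}\sup_{B_{t_2}}f.
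\end{equation}
Taking $t_1=2$ and $t_2=4$ gives the bound by $\osc_{B_4}v$.

Let $\varsigma=2\beta/(1+\beta)<2$, with $\beta$ from \eqref{fs}. As $f=0$ on $B_1$ and $\nu>n$, Morrey's inequality gives
\[
\sup_{B_{t_2}}f\lesssim\|\nabla f\|_{L^\nu(B_{t_2})}\le\|\nabla v\|_{L^\infty(B_{t_2})}^{1-\varsigma/\nu}\|\nabla f\|_{L^\varsigma(B_4)}^{\varsigma/\nu}.
\]
By \eqref{drop} and Young's inequality,
\[
\|\nabla v\|_{L^\infty(B_{t_1})}\le\tfrac12\|\nabla v\|_{L^\infty(B_{t_2})}+C(t_2-t_1)^{-\Lambda\nu/\varsigma}\|\nabla f\|_{L^\varsigma(B_4)}.
\]
The usual iteration over radii gives $\|\nabla v\|_{L^\infty(B_3)}\lesssim\|\nabla f\|_{L^\varsigma(B_4)}$. By H\"older's inequality and \eqref{fs}, the right side is at most $Co_j(v)$. So $\sup_{B_3}f\lesssim o_j(v)$, and \eqref{drop} with $t_1=2$, $t_2=3$ completes the proof.\qed

\section{Proof of Theorem~\ref{main}}

In this section constants may also depend on $p$ and $C_p$, and we may assume $M>0$. In case (a) let $\cL_*$ be the operator with small oscillation, and in case (b) let $\cL_*=\cL_0$. Let $\omega$ be the harmonic measure of the other operator, and let $\cL^k$ be the smooth operators which define it. Denote by $b_j^k$ and $F_\rho^k$ the quantities \eqref{Fdef} for $\cL^k$. By dominated convergence,
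\[
b_j^k\to a_j:=\Big(\fint_{2B_j}|A_1-A_0|^q\Big)^{1/q}.
\]
Since $a_j\lesssim\sa_q$ on $B_j$, condition \eqref{carl} gives
\begin{equation}\label{dcarl}
\sum_{B_j\subset T_r(z)}a_j^2r_j^{n-1}\lesssim Mr^{n-1}.
\end{equation}

We first show that for each $\rho>0$ and all large $k$,
\begin{equation}\label{mbound}
G^kF_\rho^k\le m:=CMe^{CM}\quad\text{in }D.
\end{equation}
Take $\psi_j\in C(\dd)$ with $0\le\psi_j\le1$, equal to $1$ on $\triangle_{\delta(x_j)}(\hat x_j)$ and supported in $\triangle_{2\delta(x_j)}(\hat x_j)$. Let $\cL'$ be any strongly solvable operator. Then $\int\psi_j\,d\omega'^x\gtrsim1$ on $B_j$, by \eqref{bdry} and a Harnack chain. By \eqref{rsq} and the maximum principle, $G'(r_j^{-2}\chi_{B_j})(x)\lesssim\int\psi_j\,d\omega'^x$ in all of $D$. Let $J(x)$ be the set of $j$ such that $r_j\ge\rho$ and $B_j$ meets $B_{R_0\delta(x)}(x)$. Lemma~\ref{pot} gives
\[
\sup_DG'F_\rho^k\lesssim\sup_{x\in D}\sum_{j\in J(x)}(b_j^k)^2\int\psi_j\,d\omega'^x.
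\]
We use this with $\cL'=\cL_*$ if $\cL_*=\cL_0$, and with $\cL'=\cL^k$ otherwise. Only finitely many $j$ occur. So in both cases the right side converges, as $k\to\infty$, to
\[
\sup_{x\in D}\int S_x\,d\omega_0^x,\qquad\text{where }S_x=\sum_{j\in J(x)}a_j^2\psi_j.
\]
The function $S_x$ is supported in a boundary ball $\triangle$ of radius $C\delta(x)$. Let $\cM_\sigma$ be the maximal operator on $\dd$. For $\phi\ge0$, \eqref{dcarl} and Carleson's embedding lemma give
\[
\int S_x\phi\,d\sigma\lesssim M\int_{C\triangle}\cM_\sigma\phi\,d\sigma\lesssim M\delta(x)^{(n-1)/p}\|\phi\|_{L^{p'}(d\sigma)}.
\]
Thus $\|S_x\|_{L^p(d\sigma)}\lesssim M\delta(x)^{(n-1)/p}$. The point $x$ belongs to the cone at every point of $\triangle_{\delta(x)}(\hat x)$, so $\cD_p$ for $\cL_0$ implies
\[
\int S_x\,d\omega_0^x\lesssim\delta(x)^{-(n-1)/p}\|S_x\|_{L^p(d\sigma)}\lesssim M.
\]
This proves \eqref{mbound} directly if $\cL'=\cL^k$, and through Theorem~\ref{local}(i) if $\cL'=\cL_*$.

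Apply Theorem~\ref{local}(ii), let $k\to\infty$, and then let $\rho\to0$. Whenever $0<s\le2$ and $sm\le c_0(s-1)^2$, we find for all $x\in D$ that
\begin{equation}\label{holder}
\int g^s\,d\omega^x\lesssim\Big(\int g\,d\omega_*^x\Big)^s\quad(s<1),\qquad
\Big(\int g\,d\omega_*^x\Big)^s\lesssim\int g^s\,d\omega^x\quad(s>1).
\end{equation}
By approximation, this holds for all bounded Borel $g\ge0$.

Whatever the size of $M$, a small $s>0$ is admissible. Taking $g=\chi_Y$ and using \eqref{pole}, we get
\[
\frac{\omega(Y)}{\omega(\triangle)}\lesssim\Big(\frac{\omega_*(Y)}{\omega_*(\triangle)}\Big)^s,\qquad Y\subset\triangle.
\]
So $\omega\in A_\infty(d\omega_*)$. Since $A_\infty$ is an equivalence relation among doubling measures and $\omega_0\in A_\infty(d\sigma)$, we conclude that $\omega_1\in A_\infty(d\sigma)$. This is the first assertion.

Finally, choose $t\in(1,2]$ such that $\cL_0$ satisfies $\cD_{p/t}$. If $M$ is small, both $s=1/t$ and $s=t$ are admissible. Use the former if $\cL_*=\cL_0$, and the latter otherwise. In either case \eqref{holder} gives
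\[
\int|g|\,d\omega_1^x\lesssim\Big(\int|g|^t\,d\omega_0^x\Big)^{1/t}.
\]
Taking nontangential maximal functions and applying $\cD_{p/t}$ to $|g|^t$, we obtain $\cD_p$ for $\cL_1$.\qed

\section{Proof of Theorem~\ref{counter}}

The first two subsections are valid for all $n\ge2$ and will be used again in Section~\ref{s:sharp}.

\subsection{Laminates}
A set $\cK$ of pairs of positive definite matrices is \emph{admissible} if it is compact and convex and contains $(I,I)$.

\begin{defn}\label{att}
Let $P_0,P_1$ be constant positive definite matrices. The \emph{cost} $\cost(P_0,P_1)=\cost_\cK(P_0,P_1)$ is the infimum of the numbers $v\ge0$ with the following property. For every bounded open set $U$ and every $\eta>0$, there are a measurable pair $(A_0,A_1):U\to\cK$ and linear maps $X\mapsto w_k^X\in C^{1,1}_c(U)$, $k=0,1$, defined for symmetric $X$ with $P_k:X=0$, such that
\[
\int_U|A_1-A_0|\le v|U|+\eta,\qquad
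\|w_k^X\|_\infty+\|A_k:(X+\nabla^2w_k^X)\|_{L^n(U)}\le\eta|X|.
\]
The pair $(P_0,P_1)$ is \emph{attainable} if its cost is finite.
\end{defn}

The cost does not change when $P_0$ and $P_1$ are multiplied by positive scalars, possibly different ones. If $(P_0,P_1)\in\cK$, the cost is at most $|P_1-P_0|$. The change of variables $x\mapsto Tx$ shows that $(TP_0T^t,TP_1T^t)$ is attainable for any admissible $\cK'\supset T\cK T^t$ when $(P_0,P_1)$ is attainable for $\cK$. If $T$ is orthogonal, the cost does not increase. The first integral in the definition matters only in Section~\ref{s:sharp}.

\begin{lem}\label{lam}
Let $e$ be a unit vector, and let $(P_0^i,P_1^i)$ be finitely many attainable pairs with $P_0^ie\cdot e=P_1^ie\cdot e=:p_i$. Put $\theta_i=p_i/\sum_lp_l$. Then
\[
\cost\Big(\sum_iP_0^i,\sum_iP_1^i\Big)\le\sum_i\theta_i\,\cost(P_0^i,P_1^i).
\]
\end{lem}

\begin{proof}
Divide $\R/\mathbb Z$ into intervals $I_i$ of lengths $\theta_i$. Fix $k$ and $X$ with $\sum_iP_k^i:X=0$. Put $t_i=-(P_k^i:X)/p_i$ and $X_i=X+t_i\,e\otimes e$. Then $P_k^i:X_i=0$ and $\sum\theta_it_i=0$. So there is a unique periodic $\psi\in C^{1,1}$ of mean zero with $\psi''=t_i$ on $I_i$.

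Take $\phi\in C_c^\infty(U)$ with $0\le\phi\le1$, equal to $1$ on an open set $U'$ such that $|U\setminus U'|$ is small. Let
\[
w(x)=\phi(x)\,l^{-2}\psi(l\,x\cdot e).
\]
For $l$ large, $\|w\|_\infty/|X|$ is small and $|X+\nabla^2w|\le C|X|$, where $C$ depends only on the given matrices. On the open set $U_i=\{x\in U':l\,x\cdot e\in\operatorname{int}I_i\}$ we have $X+\nabla^2w=X_i$. These sets do not depend on $k$ or $X$, and $|U_i|\to\theta_i|U'|$ as $l\to\infty$.

On $U_i$ use the fields given by Definition~\ref{att} for the $i$th pair, and add the corresponding function $w_k^{X_i}$ to $w$. On the rest of $U$ put $A_0=A_1=I$. That set contributes at most $C|U\setminus U'|^{1/n}|X|$ to the $L^n$ norm, and nothing to $\int|A_1-A_0|$.
\end{proof}

Let $\{Q_j\}$ be a decomposition of $D$ into closed Whitney cubes.

\begin{prop}\label{trans}
Let $P_0,P_1:D\to\cE(\lambda)$ be smooth, and let $\cK_j\subset\cE(\lambda_1)^2$ be admissible. Suppose that $\cost_{\cK_j}(P_0(x),P_1(x))\le v_j$ for $x\in Q_j$, where $0<v_j<\infty$. Given $0<\eta<1$, there are $A_0,A_1$, smooth in $D$, such that \eqref{comp} holds and, for every $j$,
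\[
(A_0,A_1)\in\cK_j\ \text{ on }Q_j,\qquad\fint_{Q_j}|A_1-A_0|\le2v_j.
\]
\end{prop}

\begin{proof}
Fix $\eta_j>0$ with small sum $\bar\eta$. By Harnack's inequality and the Schauder estimates, each positive solution $u$ of $P_k:\nabla^2u=0$ in $D$ satisfies $\|u\|_{C^3(Q_j)}\le C_j\min_{Q_j}u$.

Divide $Q_j$ into small cubes $Q$. On the interior of each $Q$ use the fields $A_0,A_1$ of Definition~\ref{att} for the pair $(P_0(x_Q),P_1(x_Q))$. Given $u$, let $w=w_k^X$ on $Q$, where $X=\nabla^2u(x_Q)$. Then, on $Q$,
\[
A_k:\nabla^2(u+w)=A_k:(X+\nabla^2w_k^X)+A_k:(\nabla^2u-X).
\]
Take the cubes small, and then the errors in Definition~\ref{att} small. For $k=0,1$ and all such $u$ simultaneously, we obtain
\begin{equation}\label{err}
\|w\|_{L^\infty(Q_j)}+\|A_k:\nabla^2(u+w)\|_{L^n(Q_j)}\le\tfrac12\eta_j\min_{Q_j}u,
\end{equation}
and also $\fint_{Q_j}|A_1-A_0|\le2v_j$.

By linearity in $X$, we have $|\nabla^2(u+w)|\le C_j'\min_{Q_j}u$ on $Q_j$. We may therefore smooth the coefficients. Extend the pair by $(I,I)$ outside $Q_j$, mollify it, and interpolate with $(I,I)$ by a cutoff supported in the interior of $Q_j$. The values stay in $\cK_j$, and $\int_{Q_j}|A_1-A_0|$ does not increase. If the change is small in $L^n$, then \eqref{err} survives without the factor $\frac12$. The resulting matrices are smooth in $D$.

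Fix $k$ and a positive $g\in C(\dd)$. Let $u$ and $v$ be the solutions with data $g$ for $P_k$ and $A_k$, and put $\Lambda=\sup u/v<\infty$. Let $f=\cL_k(u+w)$ and $z_j=G_k(|f|\chi_{Q_j})$. By the ABP principle and \eqref{err}, $z_j\le C\eta_j\Lambda v$ on $Q_j$. By the maximum principle the same holds in $D$. The function $u+w-v$ tends to $0$ at $\dd$, and $f\in L^n(D)$. So the ABP principle gives $|u+w-v|\le\sum z_j$, whence
\[
|u-v|\le\bar\eta u+C\bar\eta\Lambda v.
\]
For small $\bar\eta$ this implies first $\Lambda\le2$, and then $|u-v|\le\eta u$.
\end{proof}

\subsection{A singular harmonic measure}
Put $\mathsf e(x)=(1+\log(\diam D/\delta(x)))^{-1/2}$.

\begin{prop}\label{sing}
For every $t\in(0,\frac12]$ there is a matrix $P$, smooth in $D$, with $|P-I|\le t\,\mathsf e$ and $\omega_P\perp\sigma$.
\end{prop}

\begin{proof}
The function $H(x)=x_1x_2|x|^{-n-2}$ is harmonic off the origin and homogeneous of degree $-n$. Let $\ell_i=K^{-i}\diam D$ with $K$ large. For $i\ge1$ let $Z_i$ be a maximal $\ell_{i-1}$-separated subset of $\dd$. For $z\in Z_i$ choose $y_{i,z}\in B_{\ell_i}(z)$ with $\dist(y_{i,z},D)\gtrsim\ell_i$, and put
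\[
f_i(x)=\sum_{z\in Z_i}\ell_i^nH(x-y_{i,z}).
\]
Comparing the sum with an integral over $\dd$, we get, with constants independent of $K$,
\begin{equation}\label{fi}
|\nabla^kf_i|\lesssim\ell_i(\ell_i+\delta)^{-1-k}\quad\text{in }D,\qquad k=0,1,2.
\end{equation}
Let $T=\sum_ii^{-1/2}\nabla^2f_i$. By analyticity, homogeneity and compactness, each $z\in Z_i$ has a ball $B_{i,z}\subset T_{\ell_i}(z)$, of radius and distance to $\dd$ comparable to $\ell_i$, on which $|\nabla^2H(x-y_{i,z})|\gtrsim\ell_i^{-n-2}$. By \eqref{fi} and the separation of $Z_i$, all the other terms of $T$ add up to $O(K^{-1}i^{-1/2}\ell_i^{-2})$ on this ball. Fix $K$ large. Then
\[
|T|\gtrsim i^{-1/2}\ell_i^{-2}\ \text{ on }\Omega_i=\bigcup_{z\in Z_i}B_{i,z},\qquad
|T|\lesssim\mathsf e\,\delta^{-2}\ \text{ in }D.
\]
Let $\tilde\delta\approx\delta$ be a smooth regularized distance, and put $P=I+t'\tilde\delta^2T$ with $t'>0$ so small that $|P-I|\le t\,\mathsf e$. From now on constants may depend on $K$ and $t'$.

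Let $u_m=\sum_{i\le m}i^{-1/2}f_i$ and $s_m=\sum_{i\le m}1/i$. The function $u_m$ is harmonic near $\overline D$, and $\sup_m|u_m(x)|<\infty$ for each $x\in D$. Put
\[
h_m=P:\nabla^2u_m=t'\tilde\delta^2\,T:\nabla^2u_m.
\]
By \eqref{fi}, the quantity $|\nabla u_m|^2+|h_m|$ is at most $C\mathsf e^2\delta^{-2}$ where $\delta\ge\ell_m$, and at most $C\ell_m^{-2}$ elsewhere. By \eqref{layer}, for both the Laplacian and $P$,
\begin{equation}\label{sm}
G(|\nabla u_m|^2+|h_m|)\lesssim s_m.
\end{equation}
Let $g_m=u_m/s_m$ on $\dd$. Applying \eqref{green} for the Laplacian to $u_m^2$, we see that $g_m\to0$ in $L^2(d\omega_I)$. Hence $g_m\to0$ in $\sigma$-measure.

Now let $G=G_P$ and $V=Gh_m$, so that $|V|\lesssim s_m$. Applying \eqref{green} to $V^2$ gives $G(|\nabla V|^2)\lesssim s_m^2$. The function $u_m+V$ is the solution for $P$ with data $u_m$. Applying \eqref{green} to its square, we obtain
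\begin{equation}\label{L2}
\limsup_m\int g_m^2\,d\omega_P^x\le C,\qquad x\in D.
\end{equation}
Next, \eqref{fi} gives $|T-\nabla^2u_m|\lesssim\ell_m\delta^{-3}$. Therefore
\[
h_m\ge c\sum_{i\le m}i^{-1}\ell_i^{-2}\chi_{\Omega_i}-C\ell_m(\ell_m+\delta)^{-3}.
\]
The last term has bounded potential, by \eqref{layer}. Comparison with a paraboloid gives $G\chi_{\Omega_i}\gtrsim\ell_i^2$ on each $\frac12B_{i,z}$. The weak Harnack inequality extends this bound to $\{\delta=\ell_i\}$, and the minimum principle extends it to $\{\delta\ge\ell_i\}$. So \eqref{green} yields
\begin{equation}\label{L1}
\liminf_m\int g_m\,d\omega_P^x\ge c,\qquad x\in D.
\end{equation}

Let $S$ be a $\sigma$-null Borel set carrying the singular part of $\omega_P^x$. By Harnack's inequality, one set serves for all $x$. Since $g_m\to0$ in $\sigma$-measure, \eqref{L2} implies $\int_{\dd\setminus S}g_m\,d\omega_P^x\to0$. Then \eqref{L1}, \eqref{L2} and the Cauchy--Schwarz inequality give $\omega_P^x(S)\ge c_1>0$ for all $x$.

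Let $Y\subset\dd\setminus S$ be compact. The solution $\omega_P^x(Y)$ is at most $1-c_1$, and it vanishes continuously on $\dd\setminus Y$. By the maximum principle, $\omega_P^x(Y)\le(1-c_1)\int g\,d\omega_P^x$ for every continuous $g\ge\chi_Y$. Letting $g\downarrow\chi_Y$ gives $\omega_P^x(Y)=0$. Thus $\omega_P$ is carried by $S$.
\end{proof}

\subsection{Amplification}
We identify diagonal matrices with vectors, on which products and exponentials act entry by entry. Thus $I=\one=(1,\dots,1)$. Write $\osc x=\max x_l-\min x_l$. Fix $d_0>0$. For $\varepsilon>0$ and $0<\tau\le1/(2n)$ let
\[
\cK=\{(A_0,A_1)\in\cE(\tau^2)^2:|A_1-A_0|\le\varepsilon\},\qquad
\cX=\{x\in\R^n:(\one,e^x)\text{ is attainable}\}.
\]
The set $\cX$ is invariant under adding multiples of $\one$. It contains every $x$ whose oscillation is small enough in terms of $\varepsilon$.

\begin{lem}\label{step}
There are $C_0$ and $\tau_0>0$, depending only on $n$ and $d_0$, such that the following holds for $\tau\le\tau_0$. Let $d=\osc x\le2d_0$ and fix an index $i$. For each $j\ne i$ let $y^j\in\R^n$ satisfy
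\[
\osc y^j\le d,\qquad y^j_j-y^j_i=x_j-x_i.
\]
Then there are $z^j\in\R^n$ with $\osc(z^j-y^j)\le C_0\tau d$, such that $x\in\cX$ whenever $z^j\in\cX$ for all $j\ne i$.
\end{lem}

\begin{proof}
Normalize $x_i=y^j_i=0$. Let $e_1,\dots,e_n$ be the standard basis, and put
\[
b^j=\tau\one+(1-n\tau)e_j,\qquad j=1,\dots,n.
\]
Then $\sum_jb^j=\one$. Let $r^i=\one$. For $j\ne i$ put $r^j_l=\exp(y^j_l)$ when $l\ne j$, and define the remaining entry by
\[
\big(1-(n-1)\tau\big)\big(r^j_j-e^{x_j}\big)=\tau\sum_{l\ne j}\big(e^{x_j}-r^l_j\big).
\]
Then $\sum_jb^jr^j=e^x$, and $r^j_i=1$ for all $j$. The right side above is $O(\tau d)$. So for small $\tau$ the entries of $r^j$ are positive and $\log r^j=y^j+O(\tau d)$. By Lemma~\ref{lam} with $e=e_i$, we have $x\in\cX$ as soon as all the pairs $(b^j,b^jr^j)$ are attainable. For $j=i$ this pair belongs to $\cK$.

For $j\ne i$ define $z^j$ by
\[
r^j/r^j_j=\tau\one+(1-\tau)e^{z^j}.
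\]
Then $z^j_j=0$, and $\osc(z^j-y^j)=O(\tau d)$. The vector $\bar b^j=b^j-\tau(1-\tau)\one$ has all its entries in $[\tau^2,1]$, and they equal $\tau^2$ off the $j$th place. Checking entry by entry, we find
\[
\big(b^j,\ b^jr^j/r^j_j\big)=(\bar b^j,\bar b^j)+\tau(1-\tau)\big(\one,e^{z^j}\big).
\]
The first pair on the right belongs to $\cK$. By Lemma~\ref{lam} with $e=e_j$, the pair $(b^j,b^jr^j)$ is attainable if $z^j\in\cX$.
\end{proof}

Now let $n\ge3$, and fix $\tau=\min\{\tau_0,1/(2n),1/(12C_0)\}$. This choice does not depend on $\varepsilon$. We claim that
\begin{equation}\label{all}
\osc x\le d_0\quad\Longrightarrow\quad x\in\cX.
\end{equation}
Let $d=\osc x\le d_0$. Apply Lemma~\ref{step} with $i=1$, taking for $y^j$ the vector with $x_1$ in the first place, $x_j$ in the $j$th place, and $(x_1+x_j)/2$ elsewhere. Let $z=z^j$ be one of the resulting vectors, so that $\osc z\le2d$. Since $n\ge3$, there is an index $l\notin\{1,j\}$. For this index,
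\[
|z_k-z_l|\le d/2+C_0\tau d,\qquad k=1,\dots,n.
\]
Apply the lemma again, now to $z$ with $i=l$, using for $k\ne l$ the vector with $z_k$ in the $k$th place and $z_l$ elsewhere. The vectors obtained have oscillation at most $d/2+3C_0\tau d\le3d/4$.

Thus $x\in\cX$ provided that $\cX$ contains all vectors of oscillation at most $3d/4$. Finitely many repetitions bring us to vectors known to lie in $\cX$. This proves \eqref{all}.

\subsection{Conclusion}
Take $d_0=1+4\log(1/\lambda)$ and $\lambda_1=\lambda\tau^2$. Any pair in $\cE(\lambda)^2$ has the form $(TT^t,Te^xT^t)$ with $TT^t\in\cE(\lambda)$ and $\osc x\le d_0$. By \eqref{all} and a change of variables, it is attainable for
\[
\cK_j=\big\{(A_0,A_1)\in\cE(\lambda_1)^2:|A_1-A_0|\le\min_{Q_j}\varphi\big\}.
\]
Its cost is then at most $\min_{Q_j}\varphi$. Proposition~\ref{trans} gives the first assertion of Theorem~\ref{counter}.

For the second, take $P_0=I$, take $P_1$ from Proposition~\ref{sing}, and let $\varphi$ be a small multiple of $\delta$. By \eqref{comp}, $\cL_0$ inherits $\cD_p$ from the Laplacian, and $\omega_1\perp\sigma$.\qed

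\section{Proof of Theorem~\ref{sharp}}\label{s:sharp}

Let $\cK=\{(A_0,A_1):|A_0-I|\le\varrho,\ |A_1-I|\le\varrho\}$. Put $\beta=\frac12+\tau$. For $0\le i\le n$, let $b^i$ be the vector whose first $i$ entries are $(1-\beta)/\beta$ and whose other entries are $1$. Let $\bar b^i=b^{i-1}-\beta b^i$ for $i\ge1$. Fix $\tau>0$ so small that all $b^i$ and $2\bar b^i$ lie within $\varrho/4$ of $I$. The pairs $(\bar b^i,\bar b^i)$ then have cost zero. Define
\[
\Gamma_i(t)=\sup\{\cost(b^i,b^ie^x):\osc x\le t\}.
\]
Since $b^n$ is a multiple of $b^0=\one$, we have $\Gamma_n=\Gamma_0$. If $t_0$ is small, the pairs in the definition of $\Gamma_i(t_0)$ lie in $\cK$ once we normalize $x_1=0$. Hence $\Gamma_i(t_0)\le1$.

Let $1\le i\le n$ and $\osc x\le t\le t_0/2$, and normalize $x_i=0$. Define $y$ by $e^y=\one+(e^x-\one)/\beta$. Then $y_i=0$. Since $1/\beta<2$, we also have $\osc y\le2t$ if $t_0$ is small. Moreover,
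\[
(b^{i-1},b^{i-1}e^x)=(\bar b^i,\bar b^i)+\beta\,(b^i,b^ie^y).
\]
In Lemma~\ref{lam} with $e=e_i$, the last pair has weight $\beta b^i_i=1-\beta$. Hence
\[
\Gamma_{i-1}(t)\le(\tfrac12-\tau)\,\Gamma_i(2t).
\]
Define $\gamma>0$ by $2^{-1-\gamma}=\frac12-\tau$. Iterating cyclically in $i$ gives $\Gamma_0(t)\le Ct^{1+\gamma}$ for $t\le t_0$, where $C$ depends on $\varrho$. As $\cK$ is invariant under rotations,
\[
\cost(I,P)\le C|P-I|^{1+\gamma}\qquad\text{for all symmetric $P$ near }I.
\]

Apply Proposition~\ref{trans} with $P_0=I$, with $P_1$ from Proposition~\ref{sing} for a small $t$, and with $v_j=C\sup_{Q_j}\mathsf e^{1+\gamma}$. Then $|A_k-I|\le\varrho$, $\cL_0$ satisfies $\cD_p$ for $p\ge2$, and $\omega_1\perp\sigma$. Since $|A_1-A_0|\le1$, we have $\sa_q^q\le\sa_1\le C\mathsf e^{1+\gamma}$. That is,
\[
\sa_q(x)^2\le C\big(1+\log(\diam D/\delta(x))\big)^{-(1+\gamma)/q}.
\]
For $1<q<1+\gamma$ the right side is integrable against $d\delta/\delta$ on $(0,\diam D)$, so \eqref{carl} holds.\qed

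\end{document}
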